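# The Bishop–Jones theorem for polynomial Julia sets, and Bowen's dichotomy for all rational maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every polynomial without indifferent cycles, we prove that the Hausdorff and box dimensions of the Julia set coincide, and that they equal the hyperbolic dimension unless the Julia set has positive area. Nothing is assumed about the recurrence of the critical points. For an arbitrary rational map, we prove that the three dimensions coincide whenever the hyperbolic dimension is at most one. We deduce that a rational Julia set which is not a circle or a circular arc either has hyperbolic dimension greater than one, or is purely unrectifiable of finite length. This extends Bowen's dichotomy to every Julia set containing a continuum, and determines which Julia sets are removable for bounded analytic functions.

## 1. Introduction

Let $f$ be a rational map of degree $d\ge2$ with Julia set $J$. Its *hyperbolic dimension* $h$ is the supremum of the Hausdorff dimensions of the compact, forward invariant, uniformly expanding subsets of $J$ [Sh]. Thus
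$$h\le \dim_H J\le \overline{\dim}_B J,$$
where $\dim_B$ denotes box (Minkowski) dimension. Call $J$ *circular* if it is a circle or an arc of a circle on the sphere. Let $P$ be the closure of the union of the forward orbits of the critical values.

Graczyk, Jones and Mihalache [GJM] developed their theory of mean wiggly continua to carry the Bishop–Jones dimension theory of Kleinian limit sets over to non-uniformly hyperbolic Julia sets. Their dynamical application assumes the topological Collet–Eckmann condition. We address the two basic questions of this programme without any expansion hypothesis.

**Question 1. If $J$ has zero area, do the three dimensions agree?**

The analogue for finitely generated Kleinian groups is a theorem of Bishop and Jones [BJ], [Bi]. For rational maps, positive answers have required control of the critical orbits. They cover geometrically finite maps [Su], [Mc], maps satisfying summability or backward contraction conditions [GS], [LS], [RS], and Feigenbaum maps [AL1]. The argument of Avila and Lyubich [AL1] extends beyond Feigenbaum maps, but does not treat critical orbits that are dense in $J$. They record the general equality of these dimensions and the Poincaré exponent as unknown. The area hypothesis is necessary: there are Feigenbaum polynomials with $\operatorname{area}J>0$ and $h<2$ [AL2].

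**Question 2 (Bowen's dichotomy). If $J$ contains a nondegenerate continuum and is not circular, is its dimension greater than one?**

This is known for polynomials [Zd], [PZ], and for Julia sets that are Jordan curves [Ha]. Przytycki [P2] proved a version for boundaries of simply connected attracting basins, and [GJM] proved a geometric version for connected Julia sets of topological Collet–Eckmann maps. The recent preprint [DD] establishes the dichotomy for all *connected* rational Julia sets.

### Results

**Theorem A.** *Let $f$ be a polynomial of degree at least two without indifferent cycles. There is $C$ such that for all small $r>0$,*
$$\operatorname{area}\{z:0<\operatorname{dist}(z,J)\le r\}\le r^{2-h}\,(\log 1/r)^C. \tag{1.1}$$
*Consequently:*

1. *If $\operatorname{area}J=0$, then $h=\dim_HJ=\dim_BJ$.*
2. *In all cases $\dim_BJ$ exists and equals $\dim_HJ$.*
3. *For every $w\in\mathbb C\setminus(J\cup P)$, the critical exponent of the Poincaré series $\sum_n\sum_{f^n(y)=w}|(f^n)'(y)|^{-s}$ is $h$.*

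The polynomial may be infinitely renormalizable, its critical orbits may be dense in $J$, and $J$ may be disconnected or fail to be locally connected.

**Theorem B.** *Let $f$ be any rational map with $h\le1$. Then $\mathcal H^h(J)<\infty$ and $h=\dim_HJ=\dim_BJ$. Moreover, every $h$-conformal probability measure $m$ on $J$ satisfies*
$$m(B(z,r))\ge c\,r^h\qquad(z\in J,\ 0<r\le1) \tag{1.2}$$
*for some $c>0$.*

**Theorem C.** *Let $f$ be any rational map whose Julia set is not circular. Then either $h>1$, or $\mathcal H^1(J)<\infty$ and $J$ meets every rectifiable curve in a set of zero length. In particular, $h>1$ if $J$ contains a nondegenerate continuum.*

For connected $J$, the resulting dimension dichotomy is due to [DD]. We do not use that paper.

**Corollary D.** *If a rational Julia set $J\subset\mathbb C$ is not circular, the following are equivalent:*

1. *$h>1$;*
2. *$\dim_HJ>1$;*
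3. *$\mathcal H^1(J)=\infty$;*
4. *$J$ has positive analytic capacity;*
5. *the orthogonal projections of $J$ have positive average length.*

*Also, the condition $\dim_HJ>1$ is open in the space of rational maps of degree $d$.*

### Methods

Theorems B and C rest on a first-time version of Zalcman's rescaling argument [Za]. Every circle around a point of $J$ passes close to a ball that some iterate maps to a definite size with controlled derivative. Varying the circle gives disjoint such balls whose radii add up to a definite fraction of the radius.

Theorem A rests on a counting principle. An orbit starting at distance $r$ from $J$ can visit only $O(\log 1/r)$ members of a suitable family of $2^L$ puzzle pieces, uniformly in $L$. For $L\approx\log\log 1/r$ some piece is therefore unvisited. We steer a neighbouring orbit into that piece and pull back with bounded degree.

Throughout, $c$ and $C$ denote positive constants that depend only on $f$ and on objects fixed once for $f$. Standard facts on iteration can be found in [Mi], and on geometric measure theory in [Ma].

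## 2. Two standard facts

By Denker–Urbański [DU] and Przytycki [P1] (see [PU, Chapter 12]), there is an *$h$-conformal* probability measure $m$ on $J$. This means that
$$m(f(E))=\int_E\|Df\|^h\,dm$$
whenever $f$ is injective on the Borel set $E$, the derivative being taken in the spherical metric. Furthermore, $h$ is the least exponent of a conformal measure on $J$.

Fix such a measure $m$. Splitting an open set $U$ into Borel sets on which $f^n$ is injective gives
$$m(f^n(U))\le m(U)\,\sup_{U\cap J}\|Df^n\|^h. \tag{2.1}$$
Every open set meeting $J$ has an iterate covering $J$, so it has positive measure. By compactness, $\inf_{x\in J}m(B(x,\varepsilon))>0$ for each $\varepsilon>0$.

The second fact is Montel's theorem: the holomorphic maps from the unit disc $\mathbb D$ to $\hat{\mathbb C}\setminus J$ form a normal family. Since $J$ is completely invariant, this gives:

**(M)** *For every $\varepsilon>0$ there is $c>0$ such that, if $B$ is a disc disjoint from $J$, every iterate maps the concentric disc $cB$ to a set of spherical diameter less than $\varepsilon$. There is also $M$ such that $\|Df^n(y)\|\le M/s$ for all $n$ whenever $s\le 1$ and $B(y,s)\cap J=\emptyset$.*

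## 3. Arbitrary rational maps

In this section, balls and the distance $\sigma$ are spherical. Put $\lambda=\max\|Df\|\ge1$ and $A=2\max(\lambda,10M)$.

Call a ball $B(x,s)$ with $x\in J$ and $s\le1$ *good* if there is $n\ge0$ such that
$$\|Df^n\|\le A/s\ \text{ on }B(x,s),\qquad \|Df^n(y)\|\ge \frac1{4s}\ \text{ for some }y\in B(x,s/2).$$
When good balls are rescaled to unit size, the corresponding maps $f^n$ form a normal family with no constant limit. Hence $f^n(B(x,s/2))$ contains a ball of a fixed radius about $f^n(x)\in J$. By (2.1),
$$m(B(x,s/2))\ge c\,s^h\quad\text{for every good ball }B(x,s). \tag{3.1}$$

**Lemma 1.** *Let $z\in J$ and $0<\rho\le1$. There is a good ball $B(x,s)\subset B(z,\rho)$ with $\rho-\sigma(x,z)<3s$.*

*Proof.* On $\Delta=B(z,\rho)$ put $t(y)=\rho-\sigma(y,z)$, and define
$$E=\{y\in\Delta:\sigma(y,J)\le t(y)/10\},\qquad a_n=\sup_{y\in E}t(y)\|Df^n(y)\|.$$
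Then $a_0\le1$ and $a_{n+1}\le\lambda a_n$. The set $E$ contains a neighbourhood of $z$, where the iterates are not normal, so $(a_n)$ is unbounded. Let $n$ be the first index with $a_n\ge1$. Then $a_n\le\lambda$.

If $y\in\Delta\setminus E$, then $B(y,t(y)/10)$ misses $J$, and (M) gives $t(y)\|Df^n(y)\|\le10M$. Thus
$$t\,\|Df^n\|\le A/2\quad\text{on all of }\Delta.$$

Choose $y\in E$ with $t(y)\|Df^n(y)\|\ge1/2$. Put $s=t(y)/2$, and choose $x\in J$ with $\sigma(x,y)\le s/5$. Then $9s/5\le t(x)\le 11s/5$. Hence $B(x,s)\subset\Delta$, and $t\ge4s/5$ on this ball. Both conditions for a good ball follow, and $t(x)<3s$. ∎

**Lemma 2.** *Every ball $B(z,r)$ with $z\in J$ and $r\le1$ contains finitely many disjoint good balls whose radii satisfy $\sum s_i\ge r/36$.*

*Proof.* For each $\rho\in[r/2,r]$, take the ball $B(x,s)$ of Lemma 1. Associate with it the open interval with centre $\sigma(x,z)$ and length $6s$. This interval contains $\rho$, and it contains the image of the ball under $\sigma(\cdot,z)$.

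Finitely many of these intervals cover $[r/2,r]$. By the Vitali covering lemma, a disjoint subfamily has total length at least $r/6$. The corresponding balls are disjoint. ∎

### Proof of Theorem B

Since $h\le1$, Lemma 2 and (3.1) give
$$m\Big(\bigcup_iB(x_i,s_i/2)\Big)\ge c\sum_i s_i^h\ge c\Big(\sum_i s_i\Big)^h\ge c\,(r/36)^h. \tag{3.2}$$
This proves (1.2). A disjoint family of balls of radius $r$ centred on $J$ therefore has at most $Cr^{-h}$ members. So $J$ is covered by $Cr^{-h}$ balls of radius $2r$. Hence $\mathcal H^h(J)<\infty$ and $\overline{\dim}_BJ\le h$. ∎

**Lemma 3.** *If $h\le1$, then $\mathcal H^h$-almost every $z\in J$ lies in $B(x,s/2)$ for good balls $B(x,s)$ of arbitrarily small radius.*

*Proof.* Let $E_k$ be the closed set of points of $J$ that lie in no such half-ball with $s\le1/k$. Let $\nu$ be the restriction of $m$ to the complement of $E_k$. By (3.2), $\nu(B(z,r))\ge cr^h$ for all $z\in J$ and $r\le1/k$.

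The $5r$-covering lemma now gives $\mathcal H^h(E_k)\le C\nu(U)$ for every open $U\supset E_k$. Since $\nu(E_k)=0$, we get $\mathcal H^h(E_k)=0$ for every $k$. ∎

### Proof of Theorem C

Suppose $h\le1$. Then $\mathcal H^1(J)<\infty$ by Theorem B. Suppose also that $J$ meets a rectifiable curve in positive length. We show that $J$ is circular.

We must have $h=1$. After a rotation of the sphere, there is a compact embedded $C^1$ arc $S\subset\mathbb C$ with $\mathcal H^1(J\cap S)>0$. Almost every $z\in J\cap S$ has the following three properties:

- (a) $z$ is an interior point of $S$ and a density point of $J\cap S$ in $S$;
- (b) $m(B(z,r)\setminus S)=o(r)$ as $r\to0$;
- (c) $z\in B(x_k,s_k/2)$ for good balls $B(x_k,s_k)$ with $s_k\to0$.

Property (b) follows from differentiation of measures, since $m|_{\hat{\mathbb C}\setminus S}$ is singular with respect to $\mathcal H^1|_S$. Property (c) is Lemma 3. Fix such a point $z$.

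If $y\in J\cap B(z,r)$ is at distance at least $\varepsilon r$ from $S$, then (1.2) gives $m(B(z,2r)\setminus S)\ge c\varepsilon r$. So (b) implies
$$\sup_{y\in J\cap B(z,r)}\sigma(y,S)=o(r). \tag{3.3}$$

Let $n_k$ be the times associated with the balls in (c), and put $g_k(\zeta)=f^{n_k}(z+s_k\zeta)$. Along a subsequence, the rescaled balls converge to a disc $\Delta\ni0$, and $g_k$ converges on $\Delta$ to a nonconstant meromorphic function $g$. Let $\ell$ be the line through $0$ parallel to the tangent of $S$ at $z$. We claim that
$$g^{-1}(J)=\ell\cap\Delta.$$

If $\zeta\in\ell\cap\Delta$, then (a) gives $\zeta_k\to\zeta$ with $z+s_k\zeta_k\in J$. Hence $g(\zeta)=\lim g_k(\zeta_k)\in J$. Conversely, if $g(\zeta)\in J$, Hurwitz's theorem gives $\zeta_k\to\zeta$ with $g_k(\zeta_k)=g(\zeta)$. Then $z+s_k\zeta_k\in J$, and (3.3) shows that $\zeta\in\ell$. This proves the claim.

Choose a point of $\ell\cap\Delta$ at which $g$ is locally injective. The claim shows that a nonempty relatively open subset of $J$ is an analytic arc.

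A rational Julia set with a nonempty relatively open subset contained in a smooth curve lies in a circle. This goes back to Fatou; see [BE], [ES]. Also $J$ is connected, because it is the image of our arc under an iterate. So $J$ is circular.

For the last assertion, a nondegenerate continuum of finite length contains a nondegenerate rectifiable arc. ∎

### Proof of Corollary D

Clearly (1) implies (2), and (2) implies (3). That (2) implies (4) and (5) follows from Frostman's lemma and Marstrand's projection theorem [Ma].

If (1) fails, then $J$ is purely unrectifiable of finite length by Theorem C, so (3) fails. A purely unrectifiable compact set of finite length has zero analytic capacity by David's theorem [Da]. Almost all its projections have zero length by Besicovitch's theorem [Ma]. So (4) and (5) fail too.

Finally, Theorem B shows that $\dim_HJ>1$ if and only if $h>1$, and $h$ is lower semicontinuous in $f$ [Sh]. ∎

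## 4. Polynomials: the main estimate

From now on $f$ is a polynomial without indifferent cycles, and balls are Euclidean. Inequality (2.1) holds for Euclidean derivatives up to a constant independent of $n$, since $J$ is a compact subset of $\mathbb C$. Put
$$\delta(z)=\operatorname{dist}(z,J),\qquad D=2^{d-1}.$$

**Proposition 4.** *There is $C$ such that, if $r=\delta(z)>0$ is small and $\Lambda=(\log1/r)^C$, then*
$$m(B(z,\Lambda r))\ge r^h/\Lambda .$$

### Proof of Theorem A from Proposition 4

Consider the set $\{r/2<\delta\le r\}$. After enlarging $C$, every ball of radius $\Lambda r$ centred in this set has measure at least $r^h/\Lambda$. A maximal disjoint family of these balls has at most $\Lambda r^{-h}$ members, and the doubled balls cover the set. Its area is therefore at most $4\pi\Lambda^3r^{2-h}$. Summing over dyadic scales gives (1.1) if $h<2$. If $h=2$, then (1.1) is trivial.

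If $\operatorname{area}J=0$, then (1.1) bounds the area of the whole $r$-neighbourhood of $J$, so $\overline{\dim}_BJ\le h$. This use of zero area is Bishop's [Bi]. If $\operatorname{area}J>0$, then $\dim_HJ=\dim_BJ=2$. This proves assertions 1 and 2.

For assertion 3, a small disc about $w$ is disjoint from $P$ and from all its own forward images. Its iterated pullbacks are therefore univalent and pairwise disjoint. By Koebe's theorem and (M), each $y\in f^{-n}(w)$ satisfies $|(f^n)'(y)|^{-1}\asymp\delta(y)$, and its pullback contains $B(y,c\delta(y))$. So the Poincaré series is at most
$$C_s\int_{0<\delta<C}\delta^{s-2}\,d\operatorname{area},$$
which is finite for $s>h$ by (1.1). Conversely, the Patterson–Sullivan construction [Su] produces a conformal measure whose exponent is the critical exponent. That exponent is thus at least $h$. ∎

The rest of the paper proves Proposition 4.

By Sullivan's theorem and the classification of Fatou components, the Fatou set is the union of the basins of finitely many attracting cycles. Replacing $f$ by an iterate changes neither $J$ nor $h$, and $m$ remains conformal. So we may assume that all attracting cycles are fixed points. It suffices to treat the basin of one attracting fixed point $a$, possibly $a=\infty$. Let $\mathcal A$ be its immediate basin.

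### Two distortion tools

Let $\operatorname{qh}$ be the distance on the components of $\mathbb C\setminus J$ defined by $|dz|/\delta(z)$. Since $\delta$ is 1-Lipschitz,
$$\operatorname{qh}(y,z)\le t\quad\Longrightarrow\quad e^{-t}\le\frac{\delta(y)}{\delta(z)}\le e^{t},\qquad |y-z|\le e^t\delta(z). \tag{4.1}$$
If $\gamma$ is a smooth path in $\mathbb C\setminus(J\cup P)$, Koebe's one-quarter theorem shows that every lift of $\gamma$ by any iterate has qh-length at most
$$4\int_\gamma\frac{|d\zeta|}{\operatorname{dist}(\zeta,J\cup P)} . \tag{4.2}$$
The set $P\setminus J$ is countable and relatively closed, so it disconnects no domain in $\mathbb C\setminus J$.

**Lemma 5.** *Let $F:U\to V$ be a proper holomorphic map of degree at most $N$ between bounded simply connected domains. Each component of the preimage of a hyperbolic disc of radius $R$ maps onto that disc, and has hyperbolic diameter at most $C(R,N)$.*

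*Proof.* We may assume that $F$ is a Blaschke product and that the disc is $\{|\zeta|<\rho\}$. If $|F(z)|<\rho$, then some Blaschke factor has modulus less than $\rho^{1/N}$ at $z$. So the preimage lies in a union of at most $N$ hyperbolic discs of bounded radius. Surjectivity follows from properness. ∎

## 5. A puzzle adapted to the basin

We use a puzzle in the spirit of Branner–Hubbard and Yoccoz. We do not need its pieces to shrink to points.

**Lemma 6.** *After replacing $f$ by an iterate, there is a continuum $\Gamma\subset\hat{\mathbb C}$ containing neighbourhoods of $a$ and $\infty$, with $f(\Gamma)\subset\Gamma$ and the following properties.*

- **(Γ1)** *The set $X=\Gamma\cap J$ is a finite, possibly empty, set of repelling fixed points. Near each $x\in X$, the set $\Gamma$ consists of finitely many arcs ending at $x$ and otherwise disjoint. Each is mapped into itself by the local inverse of $f$ fixing $x$.*
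- **(Γ2)** *Every point of $\Gamma\setminus X$ has an iterate in the interior of $\Gamma$.*
- **(Γ3)** *The set $\mathcal A\setminus\Gamma$ is nonempty and has finitely many components.*
- **(Γ4)** *There is $n$ such that, for every $\zeta\in\mathcal A\setminus\Gamma$, the set $\mathcal A\cap f^{-n}(\zeta)$ meets at least two components of $\hat{\mathbb C}\setminus\Gamma$.*

*Proof.* Let $K$ be the filled Julia set and $G$ its Green function, with $G(\infty)=\infty$. We use two known facts.

The first is the landing theorem: a repelling periodic point whose component in $K$ is not a single point is the landing point of a periodic external ray. For connected $K$ see [Mi, §18]. For disconnected $K$ see [LP]; there the ray may be a one-sided limit of smooth rays, and it is still an arc parametrized by $G$.

The second is the covering property: under any rational map, all sufficiently high iterates of an open set meeting the Julia set cover a given compact set that contains no exceptional point.

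*Case 1: $a=\infty$ and $J$ is disconnected.* Take $\Gamma=\{G\ge\varepsilon\}$, with $\varepsilon$ so small that $\{G<\varepsilon\}$ is disconnected. That open set has finitely many components. Each meets $J$, and each remains connected when $K$ is removed, because $K$ is full. This gives (Γ1)–(Γ3), and the covering property gives (Γ4).

*Case 2: $a\ne\infty$.* A Riemann map $\psi:(\mathbb D,0)\to(\mathcal A,a)$ conjugates $f$ to a Blaschke product $\beta$ that is expanding on the unit circle. After iterating, $\beta$ has two fixed points $\xi_1,\xi_2$ on the circle. Linearization gives short analytic arcs $\alpha_i\subset\mathbb D$ ending orthogonally at $\xi_i$, each mapped into itself by the local inverse of $\beta$.

Let $\Sigma$ be the union of $\{|\zeta|\le1/2\}$, the arcs $\alpha_i$, and all their forward images. The images of a compact fundamental subarc eventually lie in $\{|\zeta|<1/2\}$. So $\Sigma$ is connected and is the union of a disc and finitely many analytic arcs. In particular, $\mathbb D\setminus\Sigma$ has finitely many components.

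The successive fundamental subarcs of $\psi(\alpha_i)$ have bounded hyperbolic length and tend to $\partial\mathcal A$, so their diameters tend to zero. The cluster set of $\psi(\alpha_i)$ is therefore a connected set of fixed points, that is, a single fixed point $x_i\in J$. This point is repelling. After a further iteration, a fixed external ray $R_i$ lands at it; take $R_1=R_2$ if $x_1=x_2$. Put
$$\Gamma=\psi(\Sigma)\cup\{x_1,x_2\}\cup R_1\cup R_2\cup\{G\ge1\}.$$
Properties (Γ1)–(Γ3) hold by construction.

Let $\alpha\subset\Sigma$ be a crosscut from $\xi_1$ to $\xi_2$. The set $\Gamma$ contains a Jordan curve that meets $\mathcal A$ exactly in $\psi(\alpha)$, and this curve separates the two components of $\mathcal A\setminus\psi(\alpha)$. By the covering property for $\beta$, there is $n$ such that every point of $\{1/2<|\zeta|<1\}$ has $\beta^n$-preimages on both sides of $\alpha$. Preimages of points outside $\Gamma$ lie outside $\Gamma$, so (Γ4) follows.

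*Case 3: $a=\infty$ and $J$ is connected.* If $f$ has a finite attracting fixed point, use the set $\Gamma$ constructed for it in Case 2.

Otherwise $f$ has $d$ distinct finite fixed points, all repelling, but only $d-1$ fixed rays. So some fixed point $x$ is the landing point of a non-fixed periodic ray, and hence of two periodic rays. After iterating, both rays are fixed. Let $\Gamma$ be their union with $\{x\}\cup\{G\ge1\}$.

In both situations (Γ1)–(Γ3) are clear. A conformal map of the disc cannot have a constant limit along an arc of the circle, so $J$ has points on both sides of the Jordan curve just constructed. Thus two components of $\hat{\mathbb C}\setminus\Gamma$ meet $J$, and the covering property gives (Γ4). ∎

Fix this iterate, and let $d$ and $D$ refer to it. The sets $\Gamma_n=f^{-n}(\Gamma)$ increase with $n$. They are connected, since each of their components contains $\infty$.

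A *piece of depth $n$* is a component of $\hat{\mathbb C}\setminus\Gamma_n$. Pieces are simply connected and lie in a fixed bounded set. If two pieces meet, the deeper one lies in the other. The map $f$ sends each piece of depth $n\ge1$ properly onto a piece of depth $n-1$.

The next lemma is the usual first-entry argument.

**Lemma 7.** *Let $W$ be a piece of depth $n$, and let $k\ge0$ be the first time at which $f^k(y)\in W$. Then $f^k$ maps the piece of depth $n+k$ containing $y$ onto $W$ with degree at most $D$.*

*Proof.* For $0\le i<k$, let $Y_i$ be the piece of depth $n+k-i$ containing $f^i(y)$. If $Y_i$ meets $Y_j$ with $i<j$, then $Y_i\subset Y_j$. This gives $f^{k-j+i}(y)\in W$, a contradiction. So the $Y_i$ are disjoint.

If $Y_i$ contains $c_i$ critical points counted with multiplicity, the degree is $\prod(1+c_i)\le2^{d-1}$. ∎

**Lemma 8.** *There are a piece $V$ of depth $n_0\ge1$, a component $\Omega$ of $V\cap\mathcal A$, and two univalent branches $\varphi_0,\varphi_1:V\to V$ of some $f^{-p}$, such that*
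$$\overline V\cap\Gamma=\emptyset,\qquad \varphi_0(V)\cap\varphi_1(V)=\emptyset,\qquad\varphi_i(\Omega)\subset\Omega,\qquad V\cap J\ne\emptyset.$$

*Proof.* Let $\kappa\ge2$ be the degree of $f$ on $\mathcal A$. Let $M_n$ be the largest number of points of $\mathcal A\cap f^{-n}(\zeta)$, counted with multiplicity, that lie in one piece of depth $n$, as $\zeta$ ranges over $\mathcal A\setminus\Gamma$. Then $M_{n+k}\le M_nM_k$, and (Γ4) gives $M_n<\kappa^n$ for some $n$. Hence $M_n/\kappa^n\to0$.

Fix $l$ with $d\sum_{i\ge l}\kappa^{-i}\le1/2$. Call a piece of depth $n$ *bad* if it contains a critical value of $f^l$, or if its closure meets $X$. By (Γ1), $\Gamma_n$ agrees with $\Gamma$ near each $x\in X$, where it cuts out a fixed number of sectors. So the number of bad pieces is at most some $b$ independent of $n$.

Fix $n\ge1$ with $bM_n\le\kappa^n/4$. For $k\ge n$ and $\zeta\in\mathcal A\setminus\Gamma$, a piece of depth $n$ contains at most $M_n\kappa^{k-n}$ points of $\mathcal A\cap f^{-k}(\zeta)$. Therefore
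$$\text{at most }\kappa^k/4\text{ points of }\mathcal A\cap f^{-k}(\zeta)\text{, with multiplicity, lie in bad pieces.} \tag{5.1}$$

By (Γ3), each set $\mathcal A\setminus\Gamma_k$ has finitely many components. In particular, only finitely many pieces of depth $n$ meet $\mathcal A$. The closures of those that are not bad meet $\Gamma$ in a compact subset of $\Gamma\setminus X$. By (Γ2), this compact set lies in the interior of $\Gamma_{n_0}$ for some $n_0\ge n$.

Let $\mathcal O$ be the set of components of $\mathcal A\setminus\Gamma_{n_0}$ that do not lie in bad pieces. It is finite, and it is nonempty by (5.1). For $\Omega\in\mathcal O$, let $V(\Omega)$ be the piece of depth $n_0$ containing $\Omega$. By the choice of $n_0$, its closure misses $\Gamma$.

We now count inverse branches as in Lyubich [Ly]. Let $u_k$ be the number of univalent branches of $f^{-k}$ on $V(\Omega)$ that send $\Omega$ into $\mathcal A$. Then $u_l=\kappa^l$. The images of these branches are disjoint, so fewer than $d$ of them contain a critical value of $f$. Thus $u_{k+1}\ge\kappa(u_k-d)$, and $u_k\ge\kappa^k/2$ for all $k\ge l$.

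Fix $k\ge\max(l,n,3)$. By (5.1), for each $\Omega\in\mathcal O$ at least $\kappa^k/4\ge2$ of these branches send $\Omega$ into some $\Omega'\in\mathcal O$. Such a branch sends $V(\Omega)$ into $V(\Omega')$.

These branches are the edges of a finite directed multigraph on $\mathcal O$ with all out-degrees at least two. Take a vertex $\Omega$ in a strongly connected component that no edge leaves. There are two loops at $\Omega$ with different first edges, and by repeating them we may give them equal length. They define distinct branches $\varphi_0,\varphi_1$ of the same iterate on $V=V(\Omega)$. Their images are distinct pieces of equal depth, and so are disjoint.

Finally, take $\zeta\in\Omega$. The accumulation points of $\varphi_0^j(\zeta)$ lie in $J$, because $\zeta\ne a$. They form an $f^p$-invariant subset of $\overline V$. None lies on $\partial V$, since $f^{n_0}(\partial V)\subset\Gamma$ and $\Gamma$ misses $\overline V$. So $V$ meets $J$. ∎

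**Lemma 9.** *Let $Z=\{z\in V:f^k(z)\notin V\text{ for all }k\ge n_0\}$. Every point of $V$ is within a bounded distance of $Z$ in the hyperbolic metric of $V$.*

*Proof.* For $k\ge n_0$ we have $f^k(\partial V)\subset\Gamma$, and $\Gamma$ is at positive distance from $\overline V$. By (M), there is $c>0$ with
$$V\cap B(\zeta,c\delta(\zeta))\subset Z\qquad(\zeta\in\partial V\setminus J). \tag{5.2}$$
The set $\partial V\cap J\subset f^{-n_0}(X)$ is finite. So $Z$ is nonempty, and the part of $V\setminus Z$ outside any fixed neighbourhood of $\partial V\cap J$ is relatively compact in $V$. It remains to treat points near a given $y\in\partial V\cap J$.

Near $x\in X$, both $J$ and the arcs of $\Gamma$ are invariant under the multiplier in a linearizing coordinate. Compactness of fundamental subarcs gives $\delta(\zeta)\ge c|\zeta-x|$ for $\zeta\in\Gamma$ near $x$. Near $y$, the map $f^{n_0}$ is a power map in conformal coordinates. Hence $\delta(\zeta)\ge c|\zeta-y|$ for $\zeta\in\Gamma_{n_0}$ near $y$. Together with (5.2), this gives
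$$\operatorname{dist}(z,\partial V)\ge c'|z-y|\qquad(z\in V\setminus Z\text{ near }y). \tag{5.3}$$

Given such a point $z$, travel from it along the circle centred at $y$. This circle leaves $V$, because $\Gamma_{n_0}$ joins $y$ to $\infty$. By (5.3), we meet $Z$ before leaving $V$. Until then the hyperbolic density is at most $2/(c'|z-y|)$, so the hyperbolic distance from $z$ to $Z$ is at most $4\pi/c'$. ∎

## 6. Proof of Proposition 4

Fix $w\in\Omega\setminus P$. For a word $u=u_1\dots u_L\in\{0,1\}^L$, put
$$\varphi_u=\varphi_{u_1}\circ\dots\circ\varphi_{u_L},\qquad V_u=\varphi_u(V).$$
These are $2^L$ disjoint pieces of depth $n_0+pL$, and $f^{pL}$ maps each of them univalently onto $V$.

**Lemma 10 (an orbit visits few pieces).** *There is $C_0$ with the following property. Let $f^n(y)=w$ and $L\ge1$. The number of words $u\in\{0,1\}^L$ such that $f^k(y)\in V_u$ for some $0\le k\le n-pL$ is at most*
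$$N(y):=C_0\big(1+\log^+(1/\delta(y))\big).$$

*Proof.* Let $k_1<\dots<k_j$ be the times of first entry into the pieces being counted. Let $U_i$ be the piece of depth $n_0+pL+k_i$ containing $y$, so that $U_1\supset\dots\supset U_j$. By Lemma 7,
$$F_i=f^{pL+k_i}:U_i\to V$$
has degree at most $D$.

If $i'=i+n_0\le j$, then $k_{i'}-k_i\ge n_0$. The iterate $f^{k_{i'}-k_i}$ maps $F_i(U_{i'})$ into $V$, so $F_i(U_{i'})$ misses $Z$. By Lemmas 9 and 5, some point of $U_i\setminus U_{i'}$ is within a bounded distance of $y$ in the hyperbolic metric of $U_i$.

A simply connected subdomain of $\mathbb D$ that contains $0$ and omits a point of modulus at most $\rho<1$ has conformal radius at most $4\rho/(1+\rho)^2<1$ at $0$. So the conformal radii $\tau_i$ of $U_i$ at $y$ satisfy
$$\tau_{i+n_0}\le\theta\,\tau_i,$$
where $\theta<1$ is independent of $y$, $n$ and $L$. Also $\tau_1\le C$.

By (M), $f^n(B(y,c\delta(y)))\subset V$. This disc therefore lies in the piece of depth $n_0+n$ containing $y$, and hence in $U_j$. Thus
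$$c\,\delta(y)\le \tau_j\le C\theta^{\lfloor (j-1)/n_0\rfloor},$$
which gives the bound on $j$. ∎

We take $C_0\ge2$.

**Lemma 11 (a neighbouring orbit has bounded degree).** *Let $f^n(y)=w$. There are a point $y'$ with*
$$\operatorname{qh}(y,y')\le C\log N(y),$$
*a piece $U\ni y'$, and an iterate $F:U\to V$ that is proper of degree at most $C$ and satisfies $F(y')=w$.*

*Proof.* Fix smooth paths $\gamma_i\subset\Omega\setminus P$ from $w$ to $\varphi_i(w)$, for $i=0,1$. Fix $q_0$ with
$$\sum_{q\ge q_0}2^{-\lfloor q/p\rfloor}\le\tfrac12 .$$
Let $L$ be the least integer with $2^{L-1}>N(y)$.

For $u\in\{0,1\}^L$, the concatenation
$$\gamma_{u_1},\quad \varphi_{u_1}(\gamma_{u_2}),\quad \dots,\quad \varphi_{u_1\dots u_{L-1}}(\gamma_{u_L})$$
joins $w$ to $\varphi_u(w)$ in $\Omega\setminus P$. Lift it by $f^n$ starting at $y$, and let $y_u$ be the endpoint. The lifted path consists of $L$ lifts of $\gamma_0$ or $\gamma_1$, so (4.2) gives
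$$\operatorname{qh}(y,y_u)\le CL.$$

All the points $y_u$ lie in the piece $W_0$ of depth $n_0+n$ containing $y$. For $0\le k\le n$, put $W_k=f^k(W_0)$. This piece contains $f^k(y)$ and every $f^k(y_u)$.

Discard $u$ if $V_u$ meets $W_k$ for some $0\le k\le n-q_0$. There are two kinds of such times $k$.

- If $k\le n-pL$ and $W_k$ meets $V_u$, then $W_k\subset V_u$, so $f^k(y)\in V_u$. By Lemma 10, these times discard at most $N(y)<2^{L-1}$ words in total.
- If $q=n-k$ satisfies $q_0\le q<pL$, then $W_k$ has depth $n_0+q$. It therefore meets at most one $V_v$ with $v$ of length $\lfloor q/p\rfloor$, and it discards at most $2^{L-\lfloor q/p\rfloor}$ words. These times discard at most $2^{L-1}$ words in total.

So some word $u$ survives. Put $y'=y_u$. Since $f^n(y')\in V_u$, the first entry time $k$ of $y'$ into $V_u$ satisfies $n-q_0<k\le n$.

Let $U$ be the piece of depth $n_0+pL+n$ containing $y'$, and let $F=f^{pL+n}|_U$. By Lemma 7, $f^k$ is at most $D$-to-one on $U$. The map $f^{n-k}$ has degree at most $d^{q_0}$, and $f^{pL}$ is univalent on $f^n(U)=V_u$. Hence $\deg F\le Dd^{q_0}$. Finally, $F(y')=f^{pL}(\varphi_u(w))=w$. ∎

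**Lemma 12.** *The point $y'$ of Lemma 11 satisfies $m(B(y',C\delta(y')))\ge c\,\delta(y')^h$.*

*Proof.* Fix a hyperbolic disc $V'\subset V$ centred at $w$ and meeting $J$. Let $W$ be the component of $F^{-1}(V')$ containing $y'$, and put $R=\operatorname{dist}(y',\partial U)$.

By Lemma 5, $W$ has bounded hyperbolic diameter in $U$. By Koebe's theorem, $W\subset B(y',CR)$ and $\operatorname{dist}(W,\partial U)\ge cR$. Since $V$ is bounded, Cauchy's estimate gives $|F'|\le C/R$ on $W$. Now (2.1) and $m(V')>0$ give
$$m(B(y',CR))\ge cR^h.$$

It remains to show that $R\asymp\delta(y')$. The set $W$ meets $J$, so $\delta(y')\le CR$. By the Schwarz lemma, $F$ maps $B(y',cR)$ into $B(w,\delta(w))$ for small $c$, so $\delta(y')\ge cR$. ∎

**Lemma 13.** *Every point $z$ of the basin of $a$ with $\delta(z)$ small is within a bounded qh-distance of an iterated preimage of $w$.*

*Proof.* Let $T$ be a small open disc about $a$ with $\overline T\subset\mathcal A$ and $f(\overline T)\subset T$. Every point of the basin outside $T$ has an iterate in the compact set
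$$Y=f^{-1}(\overline T)\setminus T\subset\mathbb C\setminus J.$$
Points of $Y$ are attracted to $a$ and are not periodic. So $Y$ is covered by finitely many discs $B_i$ whose doubles $2B_i$ lie in the basin and are disjoint from all their own forward images. Pullbacks of $2B_i$ of different orders are then disjoint. As in Lemma 7, every pullback is simply connected and maps onto $2B_i$ with degree at most $D$.

Choose $\zeta_i\in B_i\setminus P$. The Fatou component containing $\zeta_i$ is mapped onto $\mathcal A$ by an iterate, so it contains an iterated preimage of $w$. Join $\zeta_i$ to one such preimage by a fixed smooth path in $\mathbb C\setminus(J\cup P)$.

Now suppose $f^n(z)\in B_i$. By Lemma 5, some point of $f^{-n}(\zeta_i)$ is at bounded hyperbolic distance from $z$ in the pullback of $2B_i$. This pullback is simply connected and misses $J$, so the qh-distance is bounded too. Lifting the fixed path from that point and applying (4.2) completes the proof. ∎

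**Completion of the proof.** Let $z$ lie in the basin of $a$, with $r=\delta(z)$ small. Lemma 13 gives an iterated preimage $y$ of $w$ with $\operatorname{qh}(z,y)\le C$, so $\delta(y)\asymp r$. Lemma 11 then gives $y'$ with
$$\operatorname{qh}(z,y')\le C\log\log(1/r).$$
By (4.1), the ratios $\delta(y')/r$, $r/\delta(y')$ and $|y'-z|/r$ are all at most $(\log1/r)^C$. Lemma 12 now gives Proposition 4, and Theorem A follows. ∎

## 7. What remains open

We do not settle Question 1 for every rational map. Theorem B settles it when $h\le1$. When $h>1$, our proof requires that the Fatou set consist of attracting basins, and it requires an invariant separating set as in Lemma 6. It does not cover polynomials with indifferent cycles, or general rational maps with $1<h<2$.
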